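# A sharp Jeans criterion for inhomogeneous steady states of the gravitational Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish a Jeans criterion for exact equilibria of the gravitational Vlasov–Poisson system, assuming neither symmetry nor finite mass. We first consider steady states which are nonincreasing functions of the energy and whose density vanishes somewhere. Such a state is linearly unstable unless it is a single spherical galaxy. It follows that instability occurs as soon as the Newtonian potential of the density exceeds $JV^2$, where $V$ is the largest particle speed and $J\approx0.871$ is optimal. We also treat static Newtonian universes, sheets and filaments with more general velocity distributions. Finally, we show that linear instability implies nonlinear instability, with no condition on the particle orbits.

## 1. Introduction

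This paper deals with the Jeans instability of inhomogeneous collisionless matter. According to Jeans [14], a self-gravitating medium with typical speed $V$ is unstable when a region of size $R$ contains a mass larger than a constant times $V^2R$. The rule is derived by linearizing around a homogeneous medium, which is not an equilibrium. This is the "Jeans swindle" [2], and Kiessling [15] has explained how to give a meaning to the homogeneous computation. Genuine equilibria have been analysed in special geometries: gaseous layers by Ledoux [17], fluid cylinders by Chandrasekhar and Fermi [4], and various collisionless layers and cylinders in [7]. The question has recently been reexamined for gases [21, 23]. These works find that the wavelengths accessible to a local analysis are stable in hydrostatic equilibrium, and [23] concludes that local dispersion relations give no criterion valid for all backgrounds. To our knowledge, no Jeans criterion has been proved for equilibria of arbitrary shape.

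In the opposite direction, spherical galaxies which are decreasing functions of the energy are linearly stable, by the work of Antonov [1] and of Doremus, Feix and Baumann [5]. Lemou, Méhats and Raphaël [18] have proved their orbital stability. Our purpose is to show that, among monotone equilibria whose density vanishes somewhere, there is no other stable configuration, and to deduce a Jeans criterion with its best constant.

We produce unstable spectrum by the continuation argument of Lin [19] and Guo and Lin [10], which is related to Goodman's test for nonrotating galaxies [9]. The main difficulty is to find a negative direction when nothing is known about the shape of the equilibrium or about its orbits. To this end, we average Antonov's functional over a family of displacements, as Lawson and Simons [16] did for the area functional. With a Gaussian family of longitudinal waves, the unknown tidal field cancels exactly. We combine this with Earnshaw's trace argument [6]. The nonlinear part is a bootstrap argument in the spirit of [11, 13, 20].

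The distribution function $f(t,x,v)\ge0$, $(x,v)\in\mathbb R^3\times\mathbb R^3$, obeys

$$\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\qquad \Delta\Phi=4\pi(\rho_f-\bar\rho),\qquad \rho_f=\int f\,dv. \tag{1.1}$$

Newtonian gravity corresponds to $\bar\rho=0$, while a constant $\bar\rho>0$ represents a cosmological constant.

By a *steady state* we mean a time-independent classical solution $(f_0,\Phi_0)$ such that $f_0\not\equiv0$, $f_0$ and $\nabla f_0$ are bounded, $\Phi_0$ is bounded from below, and the energy

$$e(x,v)=\tfrac12|v|^2+\Phi_0(x)$$

is bounded on the support of $f_0$. The total mass may be infinite. We add a constant to $\Phi_0$ so that $f_0=0$ for $e\ge0$, and we set

$$\rho_0=\rho_{f_0},\qquad V=(-2\inf\Phi_0)^{1/2},\qquad U(x)=\int\frac{\rho_0(y)}{|x-y|}\,dy\in(0,+\infty].$$

A steady state is *smooth* if all derivatives of $f_0$ are bounded. It is *monotone* if $\bar\rho=0$ and

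$$f_0=F(e),\qquad F\in C^1(\mathbb R),\qquad F'\le0,\qquad F(e)>0\iff e<0. \tag{1.2}$$

In the latter case $V$ is the supremum of the particle speeds.

Let $\mathcal H=\dot H^1(\mathbb R^3)$, with $\|\psi\|_{\mathcal H}^2=\frac1{4\pi}\int|\nabla\psi|^2$. We denote by $X$ the space of $g\in L^2(\{e<1\})$ for which $\Delta\phi_g=4\pi\rho_g$ has a solution $\phi_g\in\mathcal H$, with norm $\|g\|_{L^2}+\|\phi_g\|_{\mathcal H}$. The linearized equation is $\partial_tg=Lg$, where

$$Lg=-Dg+\mathcal B\phi_g,\qquad D=v\cdot\nabla_x-\nabla\Phi_0\cdot\nabla_v,\qquad \mathcal B\psi=\nabla\psi\cdot\nabla_vf_0 .$$

We call $f_0$ *linearly unstable* if the spectrum of $L$ on $X$ meets $\{\operatorname{Re}\lambda>0\}$.

Finally, let $\theta$ be the Lane–Emden function of index $3/2$,

$$\theta''+\tfrac2s\theta'=-\theta_+^{3/2},\qquad\theta(0)=1,\qquad\theta'(0)=0,$$

let $s_1$ be its first zero, and put

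$$J=\tfrac12\big(1-s_1\theta'(s_1)\big).$$

The tables of [3] give $J\approx0.871$. Our main result is the following.

**Theorem 1.1 (Jeans criterion).** *Let $f_0$ be a monotone steady state.*

*(i) If $\rho_0$ vanishes at some point, then $f_0$ is linearly unstable unless it is compactly supported and spherically symmetric about a point.*

*(ii) If $\sup U>JV^2$, then $f_0$ is linearly unstable. This holds in particular if some ball of radius $R$ contains a mass larger than $JV^2R$.*

In some geometries, neither monotonicity nor isotropy is needed.

**Theorem 1.2 (General velocity distributions).** *A steady state is linearly unstable in each of the following cases.*

*(i) It is smooth, $\bar\rho>0$ and $\Phi_0$ is bounded. The spectrum of $L$ then contains $(4\pi\bar\rho)^{1/2}$.*

*(ii) It is even in $v$, the pair $(f_0,\Phi_0)$ is invariant under the translations along a line or a plane $Y$, and $\rho_0$ is supported within a bounded distance of $Y$.*

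These instabilities persist for the full system.

**Theorem 1.3 (Nonlinear instability).** *Let $f_0$ be a smooth, linearly unstable steady state. There exist $\delta_0>0$, a function $\psi$ with $\nabla\psi\in H^\infty(\mathbb R^3)$ and a sequence $\delta\to0$ with the following property. The solution of (1.1) with $\Phi=\Phi_0+\phi_{f-f_0}$ and*

$$f(0,x,v)=f_0(x,v+\delta\nabla\psi(x))$$

*is smooth on an interval $[0,T_\delta]$ with $T_\delta=O(|\log\delta|)$, and*

$$\|\nabla\Phi(T_\delta)-\nabla\Phi_0\|_{L^2}\ge\delta_0,\qquad \sup_{t\le T_\delta}\|f(t)-f_0\|_{L^2}\ge\delta_0 .$$

**Remark 1.4.** The constant $J$ in the condition $\sup U>JV^2$ cannot be lowered, see Lemma A.1. If $\rho_0$ is periodic in one direction, then $U\equiv+\infty$. Hence all monotone sheets, filaments, periodic chains and periodic arrays are unstable. The data in Theorem 1.3 are nonnegative, equimeasurable with $f_0$, and $O(\delta)$-close to $f_0$ in every $H^s$.

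We do not classify the monotone states whose density is positive everywhere. By (2.7) below, they satisfy $U\le V^2/2$ and thus lie below the Jeans threshold. Distributions with unbounded energies, such as Maxwellians, are not considered.

Theorems 1.1, 1.2 and 1.3 are proved in Sections 2, 3 and 4. The Appendix contains examples.

## 2. A Jeans criterion: proof of Theorem 1.1

We begin with some facts valid for every steady state. The function $\Phi_0-\inf\Phi_0$ is nonnegative and has a bounded Laplacian. By Harnack's inequality and Schauder estimates, $\nabla\Phi_0$ and $\nabla^2\Phi_0$ are bounded on $\{\Phi_0\le2\}$, as are all higher derivatives if $f_0$ is smooth. The flow $Z_t$ of $D$ is therefore global on $\{e<1\}$. It is symplectic and preserves $e$ and $f_0$.

Set $j_g=\int vg\,dv$. Velocities are bounded on $\{e<1\}$, so $\|\rho_g\|_{L^2}+\|j_g\|_{L^2}\le C\|g\|_{L^2}$. Consequently

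$$\partial_t\rho_g+\operatorname{div}j_g=0\quad\Longrightarrow\quad\|\phi_{g(t)}-\phi_{g(s)}\|_{\mathcal H}\le C\int_s^t\|g(\tau)\|_{L^2}\,d\tau. \tag{2.1}$$

Thus $e^{-tD}g=g\circ Z_{-t}$ defines a strongly continuous group on $X$, of norm at most $C(1+|t|)$. The operator $\mathcal B:\mathcal H\to X$ is bounded, because $\rho_{\mathcal B\psi}=0$. Hence $L$ also generates a group.

Let $K(t)\psi$ be the potential of $e^{-tD}\mathcal B\psi$. By (2.1), $K$ is Lipschitz continuous with values in $\mathcal L(\mathcal H)$, and $K(0)=0$. For $\lambda>0$ we define

$$M_\lambda=\int_0^\infty e^{-\lambda t}K(t)\,dt,\qquad q_\lambda(\psi)=\|\psi\|_{\mathcal H}^2-\langle M_\lambda\psi,\psi\rangle_{\mathcal H}.$$

The proof rests on four lemmas, which are established in Subsections 2.1 to 2.4.

**Lemma 2.1.** *Let $f_0$ be a steady state which is even in $v$. If $q_{\lambda_0}(\psi)<0$ for some $\lambda_0>0$ and $\psi\in\mathcal H$, then the spectrum of $L$ contains a real number $\lambda>\lambda_0$.*

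**Lemma 2.2.** *Let $f_0$ be a monotone steady state such that $q_\lambda\ge0$ for all $\lambda>0$. Then $\Phi_0$ is bounded, $U\le\sup\Phi_0-\Phi_0$, and $\Phi_0+U$ is a constant $\Phi_\infty$.*

**Lemma 2.3.** *If, in addition, $\rho_0$ vanishes at some point, then $f_0$ is compactly supported and spherically symmetric about a point.*

**Lemma 2.4.** *Every compactly supported, spherically symmetric, monotone steady state satisfies $U\le JV^2$.*

*Proof of Theorem 1.1.* Assume that $f_0$ is not linearly unstable. By Lemma 2.1, $q_\lambda\ge0$ for all $\lambda>0$, and Lemma 2.3 gives (i). If $\rho_0$ vanishes somewhere, Lemma 2.4 then yields $U\le JV^2$. Otherwise $\Phi_0<0$ everywhere, and Lemma 2.2 yields $U\le V^2/2\le JV^2$. This proves (ii), since $U(x)\ge R^{-1}\int_{B(x,R)}\rho_0$. ∎

### 2.1. The dispersion operators: proof of Lemma 2.1

For $g\in X$ and $\psi\in H^1$ we have $\langle\phi_g,\psi\rangle_{\mathcal H}=-\iint g\psi$. Moreover $\mathcal B\psi$ is the Poisson bracket $\{\psi,f_0\}$. The vector field $\{\cdot,f_0\}$ is divergence free and commutes with $Z_t$. For every steady state, an integration by parts therefore gives

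$$\langle K(t)\psi,\psi'\rangle_{\mathcal H}=-\iint(\mathcal B\psi)\,(\psi'\circ Z_t)=\iint(\psi\circ Z_{-t})\,\mathcal B\psi'. \tag{2.2}$$

This holds first for $\psi,\psi'\in C_c^\infty$, and then for $\psi,\psi'\in H^1$ by density.

If $f_0$ is even, the change of variable $v\to-v$ turns $\psi\circ Z_{-t}$ into $\psi\circ Z_t$ and $\mathcal B\psi'$ into $-\mathcal B\psi'$. So $K(t)$ and $M_\lambda$ are self-adjoint. The map $\lambda\mapsto M_\lambda$ is norm continuous and $\|M_\lambda\|\le C\lambda^{-2}$. The top of the spectrum of $M_\lambda$ is thus continuous in $\lambda$, exceeds $1$ at $\lambda_0$, and tends to $0$ at infinity. It equals $1$ at some $\lambda>\lambda_0$.

Take unit vectors $\psi_n$ with $\psi_n-M_\lambda\psi_n\to0$, and let $g_n=(\lambda+D)^{-1}\mathcal B\psi_n$. Then $\phi_{g_n}=M_\lambda\psi_n$, so $\liminf\|g_n\|_X\ge1$, while

$$(\lambda-L)g_n=\mathcal B(\psi_n-M_\lambda\psi_n)\to0\quad\text{in }X.$$

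Hence $\lambda$ belongs to the spectrum of $L$. ∎

### 2.2. Boundedness of the potential: proof of Lemma 2.2

We write $F'=F'(e)$ and $\|h\|_F^2=\iint|F'|h^2$. The operator $D$ is skew-adjoint for this weight.

*Step 1. Antonov's functional is nonnegative.* Let $\psi\in H^1$, $p=(\lambda+D)^{-1}\psi$ and $h=Dp$. Since $\mathcal B\psi=F'D\psi$,

$$\langle M_\lambda\psi,\psi\rangle_{\mathcal H}=\iint|F'|(\lambda p+Dp)\,Dp=\|h\|_F^2 .$$

The assumption therefore reads $\|h\|_F\le\|\psi\|_{\mathcal H}$.

Let $\mathcal A$ be the space of functions $a$ with bounded support which belong to the domain of $D$ in $L^2(\{e<0\})$. For $a\in\mathcal A$, let $\psi_a$ be the potential of $F'Da$. This function has bounded support and zero integral, so $\psi_a\in H^1$. Taking $\psi=\psi_a$ and using $D\psi_a=(\lambda+D)h$, we get

$$\|\psi_a\|_{\mathcal H}^2=\iint|F'|\,\psi_aDa=-\iint|F'|\,h\,(\lambda-D)a\le\|\psi_a\|_{\mathcal H}\big(\lambda^2\|a\|_F^2+\|Da\|_F^2\big)^{1/2}.$$

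Letting $\lambda\to0$ gives

$$\mathcal E(a):=\|Da\|_F^2-\|\psi_a\|_{\mathcal H}^2\ge0\qquad\text{for all }a\in\mathcal A. \tag{2.3}$$

*Step 2. Displacements.* Let $a=\xi(x)\cdot v$ with $\xi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, so that $Da=v_iv_j\partial_i\xi_j-\xi\cdot\nabla\Phi_0$. Introduce the pressure $P=\int v_1^2f_0\,dv$. It satisfies $P\le V^2\rho_0/3$ and $\nabla P=-\rho_0\nabla\Phi_0$. We also have

$$\nabla\Phi_0\int|F'|\,dv=-\nabla\rho_0,\qquad\int|F'|v_iv_j\,dv=\rho_0\delta_{ij},$$

$$\int|F'|v_iv_jv_kv_l\,dv=P(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).$$

It follows that the density of $F'Da$ is $-\operatorname{div}(\rho_0\xi)$ and that

$$\|Da\|_F^2=\int P\big((\operatorname{div}\xi)^2+|\nabla\xi|^2+\partial_i\xi_j\partial_j\xi_i\big)-\int(2\rho_0\operatorname{div}\xi+\xi\cdot\nabla\rho_0)\,\xi\cdot\nabla\Phi_0 .$$

After integrations by parts, the last term, including its sign, becomes

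$$\int\rho_0\,\xi\cdot\nabla^2\Phi_0\,\xi+\int\rho_0\nabla\Phi_0\cdot(\xi\cdot\nabla\xi-\xi\operatorname{div}\xi)=\int\rho_0\,\xi\cdot\nabla^2\Phi_0\,\xi+\int P\big(\partial_i\xi_j\partial_j\xi_i-(\operatorname{div}\xi)^2\big).$$

With $G(z)=1/|z|$, we arrive at

$$\begin{aligned}\mathcal E(\xi\cdot v)={}&\int P\big(|\nabla\xi|^2+2\partial_i\xi_j\partial_j\xi_i\big)+\int\rho_0\,\xi\cdot\nabla^2\Phi_0\,\xi\\&+\iint\partial_i\partial_jG(x-y)\,(\rho_0\xi_i)(x)\,(\rho_0\xi_j)(y)\,dx\,dy,\end{aligned} \tag{2.4}$$

where $\partial_i\partial_jG$ is understood as a distribution.

*Step 3. Averaging over longitudinal waves.* Fix $\ell>0$ and $\chi\in C_c^\infty$. For $k\in\mathbb R^3$, we add the values of (2.4) at the two fields

$$\chi(x)\,k\cos(k\cdot x/\ell)\qquad\text{and}\qquad\chi(x)\,k\sin(k\cdot x/\ell),$$

and we average over $k$ with the standard Gaussian measure. The first term of (2.4) gives the mean of

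$$\int P\big(|k|^2|\nabla\chi|^2+2(k\cdot\nabla\chi)^2+3\ell^{-2}|k|^4\chi^2\big),$$

which is $\int P(5|\nabla\chi|^2+45\ell^{-2}\chi^2)$. The second term gives $\int\rho_0\chi^2\Delta\Phi_0=4\pi\int\rho_0^2\chi^2$.

For the third term, put $z=x-y$. The mean of $k_ik_j\cos(k\cdot z/\ell)$ is $(\delta_{ij}-\ell^{-2}z_iz_j)e^{-|z|^2/2\ell^2}$. Since $G$ is homogeneous of degree $-1$,

$$(\delta_{ij}-\ell^{-2}z_iz_j)\,\partial_i\partial_jG=-4\pi\delta_{z=0}-2\ell^{-2}G .$$

The Dirac mass cancels the contribution of the second term. Hence (2.3) implies

$$2\iint\frac{e^{-|x-y|^2/2\ell^2}}{|x-y|}\,(\chi\rho_0)(x)\,(\chi\rho_0)(y)\,dx\,dy\le\int P\big(45\chi^2+5\ell^2|\nabla\chi|^2\big). \tag{2.5}$$

*Step 4. Conclusion.* The function $w=\Phi_0+V^2/2$ is nonnegative and subharmonic. Its mean over the sphere $\partial B(x,r)$ is

$$w(x)+\int_{B(x,r)}\Big(\frac1{|x-y|}-\frac1r\Big)\rho_0(y)\,dy. \tag{2.6}$$

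Fix $x_0$, let $R\ge|x_0|$, and let $x\in B(0,R)$ satisfy $\rho_0(x)>0$. Then $w(x)\le V^2/2$ and $|x-x_0|\le2R$. By Poisson's formula, $w(x_0)$ is at most $6$ times the mean of $w$ over $\partial B(x,4R)$. Therefore

$$\int_{B(x,4R)}\frac{\rho_0(y)}{|x-y|}\,dy\ge\frac{w(x_0)}6-\frac{V^2}2 .$$

We apply (2.5) with $\ell=4R$ and a cut-off $0\le\chi\le1$ which equals $1$ on $B(0,5R)$, is supported in $B(0,10R)$ and satisfies $|\nabla\chi|\le1/R$. With $m(R)=\int_{B(0,R)}\rho_0$, this gives

$$\Big(\frac{w(x_0)}6-\frac{V^2}2\Big)\,m(R)\le CV^2\,m(10R),$$

where $C$ is an absolute constant. Since $\rho_0$ is bounded and nonzero, $\liminf_{R\to\infty}m(10R)/m(R)\le10^3$. So $w(x_0)$ is bounded independently of $x_0$.

Whenever $\Phi_0$ is bounded, letting $r\to\infty$ in (2.6) gives

$$U\le\sup\Phi_0-\Phi_0. \tag{2.7}$$

Finally, $\Phi_0+U$ is bounded and harmonic, hence constant. ∎

### 2.3. Geometry of the support: proof of Lemma 2.3

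At a point where $\rho_0=0$ we have $\Phi_0\ge0$ and $U>0$. Thus $\Phi_\infty>0$. Let

$$\Omega=\{\rho_0>0\}=\{\Phi_0<0\}=\{U>\Phi_\infty\}.$$

*Step 1. The components of $\Omega$ are bounded.* If not, $\Omega$ contains a point $x_n$ with $|x_n|=n$ for every large integer $n$. As $U$ and $\Delta U$ are bounded, $U$ is Lipschitz continuous. So $U\ge\Phi_\infty/2$ on the spheres $\partial B(x_n,r_0)$, for some fixed $r_0>0$. Let $\sigma_n$ be the uniform probability measure on the $n$-th sphere, and set

$$\nu_N=\sum_{n=N}^{N^2}\frac{\sigma_n}{n\log n}.$$

The mass of $\nu_N$ tends to $\log2$. By Newton's theorem,

$$(G*\nu_N)(y)\le C\sum_{n=N}^{N^2}\frac1{n\log n\,\big(1+\big||y|-n\big|\big)}\le\frac C{\max(|y|,N)}.$$

Indeed, the terms with $|y|/2\le n\le2|y|$ occur only if $|y|\ge N/2$, and their sum is at most $C/|y|$. For the other terms, $\big||y|-n\big|\ge\frac12\max(|y|,N)$. Consequently

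$$\frac{\Phi_\infty}2\,\nu_N(\mathbb R^3)\le\int U\,d\nu_N\le C\int\frac{\rho_0(y)}{\max(|y|,N)}\,dy .$$

The right-hand side tends to $0$, because $U(0)<\infty$. This is a contradiction.

*Step 2. The set $\Omega$ is connected.* Suppose that $\Omega_1$ and $\Omega_2$ are two distinct components. We displace $\Omega_1$ rigidly. Put $\rho_1=\rho_0\mathbf 1_{\Omega_1}$ and $U_1=G*\rho_1$. Note that $\rho_1\in C^1_c$, since $\rho_0$ and $\nabla\rho_0$ vanish on $\partial\Omega_1$.

The set $\{e<0,\ x\in\Omega_1\}$ is invariant under $Z_t$. Hence $a_j=\mathbf 1_{\Omega_1}v_j$ belongs to $\mathcal A$, with $Da_j=-\mathbf 1_{\Omega_1}\partial_j\Phi_0$ and $\psi_{a_j}=\partial_jU_1$. We compute

$$\sum_{j=1}^3\mathcal E(a_j)=\int\nabla\rho_1\cdot\nabla(U-U_1)=4\pi\int\rho_1(\rho_0-\rho_1)=0 .$$

By (2.3), each $\mathcal E(a_j)$ vanishes, so $a_j$ is $\mathcal E$-orthogonal to all of $\mathcal A$. Testing against $\xi\cdot v$ with $\xi\in C_c^\infty(\Omega_2)$ gives $\int\rho_0\,\xi\cdot\nabla\partial_jU_1=0$. Thus $\nabla^2U_1=0$ in $\Omega_2$.

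Choose a ball in $\Omega_2$ whose boundary touches $\partial\Omega_2$ at a point $p$. By Hopf's lemma, $\nabla\Phi_0(p)\ne0$. So $p$ has a connected open neighborhood $N$ in which $\{\Phi_0<0\}$ is connected, hence contained in $\Omega_2$. Moreover $N$ meets a component $W$ of $\{\Phi_0>0\}$, and $W$ is unbounded by the maximum principle.

The open set $\Omega_2\cup N\cup W$ is connected, unbounded and disjoint from $\Omega_1$. The function $U_1$ is harmonic there, so $\nabla^2U_1$ vanishes on the whole of this set. This contradicts the expansion $\nabla^2U_1=(\int\rho_1)\nabla^2G+O(|x|^{-4})$ at infinity.

*Step 3. Symmetry.* We now know that $\Omega$ is bounded. Therefore $U$ is a positive $C^2$ solution of $-\Delta U=\Gamma(U)$ with $U=O(|x|^{-1})$, where $\Gamma$ is of class $C^1$ and vanishes on $[0,\Phi_\infty]$. By the theorem of Gidas, Ni and Nirenberg [8, Theorem 1], such a solution is radial about some point. ∎

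### 2.4. Comparison with a polytrope: proof of Lemma 2.4

Here $\Phi_0+U$ is harmonic and bounded from below, hence constant. The function $u=-\Phi_0$ is radial, with $u(0)=V^2/2$ and $u'=-m(r)/r^2$. If $R$ is its zero, then

$$\sup U=u(0)+m(R)/R. \tag{2.8}$$

For $r<R$ we have $\rho_0=\varrho(u)$, where

$$\varrho(u)=4\pi\sqrt2\,u^{3/2}\int_0^1F(-u(1-s))\sqrt s\,ds .$$

As $F$ is nonincreasing, the local polytropic index $n=u\varrho'(u)/\varrho(u)$ is at least $3/2$.

We use the homology variables $z=rm'/m$ and $y=m/(ru)$, see [3]. With a dot for $d/d\log r$, they satisfy

$$\dot z=z(3-z-ny),\qquad\dot y=y(z-1+y). \tag{2.9}$$

Moreover $(z,y)\to(3,0)$ as $r\to0$, and $y\to\infty$ as $r\to R$.

The function $\theta$ gives a solution $(z_*,y_*)$ of (2.9) with $n=3/2$, where $y_*=-s\theta'/\theta$. The quantity $z_*-1+y_*$ remains positive. Indeed, at a first zero we would have $y_*<1$, and its derivative would be $z_*(2-y_*/2)>0$. So $y_*$ increases from $0$ to $\infty$, and we may write $z_*=\zeta(y_*)$ and $\theta=\Theta(y_*)$, with

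$$y(\zeta-1+y)\,\zeta'=\zeta\big(3-\zeta-\tfrac32y\big),\qquad(\log\Theta)'=-\frac1{\zeta-1+y}.$$

We return to $u$ and set $h=z-\zeta(y)$. From $n\ge3/2$ we obtain

$$\dot h\le\big(3-z-\zeta(y)-\tfrac32y-y\zeta'(y)\big)\,h .$$

As $r\to0$, the bracket tends to $-3$ and $h$ is bounded. Gronwall's lemma, applied from $\log r=-\infty$, gives $h\le0$. It follows that

$$\frac d{d\log r}\log\frac u{\Theta(y)}=\frac{yh}{\zeta(y)-1+y}\le0 .$$

Hence $m/r=uy\le u(0)\,y\,\Theta(y)$. Letting $r\to R$, we find $m(R)/R\le-s_1\theta'(s_1)\,u(0)$. Together with (2.8), this gives $\sup U\le JV^2$. ∎

## 3. Steady states without monotonicity: proof of Theorem 1.2

### 3.1. Static universes

Let $\lambda=(4\pi\bar\rho)^{1/2}$. Since $\Phi_0$ is bounded and $f_0$ is smooth, all derivatives of $\Phi_0$ are bounded on $\mathbb R^3$. Differentiating $Df_0=0$ gives

$$(\lambda+D)(\partial_{x_j}+\lambda\partial_{v_j})f_0=\nabla(\partial_j\Phi_0+\lambda^2x_j)\cdot\nabla_vf_0. \tag{3.1}$$

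This identity reflects the invariance of Newtonian cosmology under accelerated translations [12]. We modulate it slowly.

Take $\vartheta\in C_c^\infty$ with $\|\nabla\vartheta\|_{L^2}=1$, and set

$$\xi(x)=\varepsilon^{3/2}(\nabla\vartheta)(\varepsilon x),\qquad g=\operatorname{div}_x(\xi f_0)+\lambda\,\xi\cdot\nabla_vf_0 .$$

Then $\|\xi\|_{L^2}=1$ and $\|\nabla\xi\|_{H^1}=O(\varepsilon)$. As $\rho_g=\operatorname{div}(\rho_0\xi)$, the field $\nabla\phi_g$ is the orthogonal projection onto gradients of

$$4\pi\rho_0\xi=\lambda^2\xi+\xi\Delta\Phi_0=\lambda^2\xi+\nabla(\xi\cdot\nabla\Phi_0)+\operatorname{curl}(\xi\times\nabla\Phi_0)+O(|\nabla\xi|).$$

Since $\xi$ is a gradient, $\nabla\phi_g=\lambda^2\xi+\nabla^2\Phi_0\,\xi+O(\varepsilon)$ in $L^2$. By (3.1), $\|(\lambda-L)g\|_{L^2}=O(\varepsilon)$.

Using $\operatorname{div}j_{f_0}=0$, we find that the density of $(\lambda-L)g$ is

$$\lambda\rho_g+\operatorname{div}j_g=\operatorname{div}(j_{f_0}\cdot\nabla\xi).$$

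Its potential is $O(\varepsilon)$ in $\mathcal H$, so $\|(\lambda-L)g\|_X=O(\varepsilon)$. On the other hand,

$$\int\nabla\phi_g\cdot\xi=4\pi\int\rho_0|\xi|^2=\lambda^2-\int\nabla\Phi_0\cdot\nabla|\xi|^2=\lambda^2+O(\varepsilon).$$

Thus $\|g\|_X$ stays away from $0$ as $\varepsilon\to0$, and $\lambda$ is in the spectrum of $L$. This proves (i).

### 3.2. Sheets and filaments

Write $x=(y,z)\in\mathbb R^d\times\mathbb R^{3-d}$, with $d\in\{1,2\}$ and $Y=\{z=0\}$. Let $\rho_0$ be supported in $\{|z|<R\}$ and put $m_0=\int\rho_0\,dz>0$. We test $q_\lambda$ with

$$\psi=p(y)\,w(z),\qquad p(y)=\ell^{-d/2}\chi(y/\ell)\cos(ky_1),$$

where $\chi,w\in C_c^\infty$, $\|\chi\|_{L^2}^2=2$, and $w=1$ for $|z|\le R$.

The motion along $Y$ is free, and the trajectories in the support of $f_0$ stay in $\{|z|<R\}$. By (2.2) and an integration by parts in $v$,

$$\langle K(t)\psi,\psi\rangle_{\mathcal H}=t\iint f_0\,\nabla p(y)\cdot\nabla p(y+tv_y)\,dx\,dv .$$

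We choose $\lambda=3Vk$. Dominated convergence and $|v_1|\le V$ give

$$\lim_{\ell\to\infty}\langle M_\lambda\psi,\psi\rangle_{\mathcal H}=k^2\iint f_0\,\frac{\lambda^2-k^2v_1^2}{(\lambda^2+k^2v_1^2)^2}\,dz\,dv\ge\frac{2m_0}{25V^2},$$

whereas

$$\lim_{\ell\to\infty}\|\psi\|_{\mathcal H}^2=\frac1{4\pi}\int\big(|\nabla w|^2+k^2w^2\big)\,dz .$$

In dimension $3-d\le2$ we can choose $w$ with $\int|\nabla w|^2$ arbitrarily small. Taking next $k$ small and $\ell$ large, we get $q_\lambda(\psi)<0$. Lemma 2.1 gives (ii). ∎

## 4. From linear to nonlinear instability: proof of Theorem 1.3

The operator $L$ need not have eigenfunctions, and particle orbits may separate faster than the instability grows. We therefore work with the Volterra equation for the potential.

### 4.1. Estimates on the resolvent kernel

Let $*$ denote convolution on $[0,t]$, and let $\mathcal R$ be the solution of

$$\mathcal R=K+K*\mathcal R=K+\mathcal R*K$$

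given by the Neumann series. It is continuous and exponentially bounded with values in $\mathcal L(\mathcal H)$, and $\mathcal R(0)=0$. The equation $\phi=h+K*\phi$ has the unique solution $\phi=h+\mathcal R*h$. We set

$$\omega=\inf\{\beta>0:\ \|\mathcal R(t)\|=O(e^{\beta t})\}.$$

**Lemma 4.1.** *If $f_0$ is linearly unstable, then $\omega>0$. Moreover, for every $\beta\in(0,\omega)$ there is $\psi\in\mathcal H$ with $\nabla\psi\in H^\infty$ such that $e^{-\beta t}\|\mathcal R(t)\psi\|_{\mathcal H}$ is unbounded.*

*Proof.* The function $g(t)=e^{tL}g_0$ satisfies

$$g(t)=e^{-tD}g_0+\int_0^te^{-(t-s)D}\mathcal B\phi_{g(s)}\,ds .$$

So $\phi_g=h+K*\phi_g$ with $\|h(t)\|_{\mathcal H}\le C(1+t)\|g_0\|_X$. If $\omega=0$, it follows that $\|e^{tL}\|=O(e^{\varepsilon t})$ for all $\varepsilon>0$, which excludes linear instability.

Suppose that the second assertion fails. The Banach–Steinhaus theorem in the Fréchet space $\{\psi\in\mathcal H:\nabla\psi\in H^\infty\}$ provides $s$ and $C$ such that

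$$\|\mathcal R(t)\psi\|_{\mathcal H}\le Ce^{\beta t}\|\nabla\psi\|_{H^s}.$$

The last expression in (2.2) shows that $\|K(t)\psi\|_{\mathcal H}\le C\|\psi\|_{L^2}$ for $\psi\in H^1$. From $\mathcal R=K+\mathcal R*K$ we deduce

$$\|\mathcal R(t)\psi\|_{\mathcal H}\le C_\varepsilon e^{(\omega+\varepsilon)t}\|\psi\|_{L^2}.$$

Given $\psi\in\mathcal H$, we apply the first bound to its Fourier frequencies below $e^{2\varepsilon t}$ and the second bound to the others. This yields

$$\|\mathcal R(t)\|\le C_\varepsilon\big(e^{(\beta+2s\varepsilon)t}+e^{(\omega-\varepsilon)t}\big),$$

which contradicts the definition of $\omega$ when $\varepsilon$ is small. ∎

### 4.2. A bootstrap argument

*Step 1. Choice of the parameters.* Since $\nabla^2\Phi_0$ is bounded on $\{\Phi_0\le2\}$, there is $\mu>\omega$ such that

$$\|e^{-tD}h\|_{H^1}\le Ce^{\mu t}\|h\|_{H^1}$$

for $t\ge0$ and $h$ supported in $\{e\le0\}$. We set $\kappa=\omega/(6\mu)$ and fix $\beta$ with $\omega/(1+\kappa)<\beta<\omega$. In particular $\beta>\omega/4$. Let $\psi$ be given by Lemma 4.1.

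Let $\eta\in(0,1)$ be a small constant, to be fixed in Step 5. For $A\ge1$, let $T$ be the first time at which $\|\mathcal R(T)\psi\|_{\mathcal H}=Ae^{\beta T}$. We put

$$\delta=\eta A^{-1}e^{-\beta T},\qquad b(t)=\eta\,e^{-\beta(T-t)}.$$

Then $\delta\to0$ as $A\to\infty$, $T\le|\log\delta|/\beta$ and $\delta\le b(0)$. Furthermore

$$\delta\|\mathcal R(t)\psi\|_{\mathcal H}\le b(t)\quad\text{on }[0,T],\quad\text{with equality at }t=T. \tag{4.1}$$

The constants $C$ below depend neither on $A$ nor on $\eta$.

*Step 2. The Cauchy problem.* The perturbation $g=f-f_0$ solves

$$\partial_tg+Dg-\nabla\phi_g\cdot\nabla_vg=\mathcal B\phi_g. \tag{4.2}$$

Its initial value belongs to $H^\infty(\mathbb R^6)$, is supported in $\{e\le C\delta\}$, has zero density, and satisfies $\|g(0)-\delta\mathcal B\psi\|_{L^2}\le C\delta^2$.

On $\{e<1\}$ the velocities and all derivatives of $\Phi_0$ are bounded. Local existence and uniqueness in every $H^s$, $s\ge5$, thus follow from the classical iteration for bounded velocity support (see [22, Chapter 1]), the norm $\|\phi_g\|_{\mathcal H}$ being controlled by (2.1). Since $f$ is transported, $|g|\le\|f_0\|_{L^\infty}$, so $\rho_g$ is bounded. Splitting the Newtonian kernel in the usual way gives

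$$\|\nabla\phi_g\|_{L^\infty}\le C\|g\|_{L^2}^{2/3},\qquad\|\nabla^2\phi_g\|_{L^\infty}\le C\big(1+\|g\|_{L^2}+\log(1+\|\nabla g\|_{L^\infty})\big). \tag{4.3}$$

By the $L^2$ estimate and (2.1), $\|g\|_X$ grows at most exponentially. The second inequality in (4.3) then bounds $\|\nabla g\|_{L^\infty}$, and hence all $H^s$ norms, on finite time intervals. The solution therefore continues as long as its support stays in $\{e\le1/2\}$.

*Step 3. A priori bounds.* Let $[0,T_*]$ be the largest subinterval of $[0,T]$ on which $f$ is supported in $\{e\le1/2\}$ and $\|\phi_g\|_{\mathcal H}\le2b$. On this interval, the $L^2$ estimate for (4.2), the bound (4.3) and $\|\nabla^2\phi_g\|_{L^2}\le C\|g\|_{L^2}$ give

$$\|g\|_{L^2}\le Cb,\qquad\|\nabla\phi_g\|_{L^\infty}\le Cb^{2/3},\qquad\|\mathcal B\phi_g\|_{H^1}\le Cb. \tag{4.4}$$

Along the characteristics of (4.2), $de/dt=-v\cdot\nabla\phi_g$. Hence, for small $\eta$, a characteristic which starts in $\{e\le C\delta\}$ at any time of $[0,T_*]$ remains in

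$$\{e\le C\eta^{2/3}\}. \tag{4.5}$$

*Step 4. Estimate of the nonlinear remainder.* Let $S(t,s)$ be the transport along these characteristics. It preserves the $L^2$ norm. For $h\in H^1$ supported in $\{e\le0\}$, Duhamel's formula reads

$$\big(S(t,s)-e^{-(t-s)D}\big)h=\int_s^tS(t,\tau)\big(\nabla\phi_{g(\tau)}\cdot\nabla_ve^{-(\tau-s)D}h\big)\,d\tau .$$

The $L^2$ norm of this expression is at most $Cb(t)^{2/3}e^{\mu(t-s)}\|h\|_{H^1}$. It is also at most $2\|h\|_{L^2}$. Interpolating between the two bounds, with weight $\omega/(4\mu)$ on the first, we obtain

$$\big\|\big(S(t,s)-e^{-(t-s)D}\big)h\big\|_{L^2}\le Cb(t)^\kappa e^{\omega(t-s)/4}\|h\|_{H^1}. \tag{4.6}$$

Now $g(t)=S(t,0)g(0)+\int_0^tS(t,s)\mathcal B\phi_{g(s)}\,ds$. Define

$$r(t)=g(t)-\delta e^{-tD}\mathcal B\psi-\int_0^te^{-(t-s)D}\mathcal B\phi_{g(s)}\,ds .$$

From (4.4), (4.6) and $\beta>\omega/4$ we get

$$\|r(t)\|_{L^2}\le C\delta^2+Cb(t)^\kappa\Big(\delta e^{\omega t/4}+\int_0^te^{\omega(t-s)/4}b(s)\,ds\Big)\le Cb(t)^{1+\kappa}.$$

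The function $r$ satisfies the continuity equation and $\rho_{r(0)}=0$. By (2.1), $\|\phi_r\|_{\mathcal H}\le Cb^{1+\kappa}$.

Taking potentials in the definition of $r$ gives $\phi_g=\delta K\psi+\phi_r+K*\phi_g$, that is,

$$\phi_g=\delta\mathcal R\psi+\phi_r+\mathcal R*\phi_r .$$

Since $(1+\kappa)\beta>\omega$, we conclude that

$$\|\phi_{g(t)}-\delta\mathcal R(t)\psi\|_{\mathcal H}\le Cb(t)^{1+\kappa}\le C\eta^\kappa b(t)\qquad\text{on }[0,T_*]. \tag{4.7}$$

*Step 5. Conclusion.* We fix $\eta$ so that $C\eta^{2/3}\le1/4$ in (4.5) and $C\eta^\kappa\le1/2$ in (4.7). In view of (4.1), both conditions defining $T_*$ are strictly improved. So $T_*=T$ and

$$\|\phi_{g(T)}\|_{\mathcal H}\ge\eta/2 .$$

Let $N=\sup_{t\le T}\|g(t)\|_{L^2}$. By (2.1) and (4.4),

$$\frac\eta2\le C\int_0^T\|g\|_{L^2}\,dt\le CN^{1/2}\int_0^Tb^{1/2}\,dt\le C(N\eta)^{1/2}.$$

Hence $N\ge c\eta$ for some $c>0$. Theorem 1.3 follows with $T_\delta=T$. ∎

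## Appendix. Examples and optimality of the Jeans constant

We check that both alternatives of Theorem 1.1 occur and that $J$ cannot be improved.

**Lemma A.1.** *(i) For every $F$ as in (1.2) and every $V>0$, there exist a monotone sheet and a monotone filament with profile $F$ and largest speed $V$.*

*(ii) For every $J'<J$, there is a smooth monotone steady state with $\sup U>J'V^2$ which is linearly and orbitally stable.*

*Proof.* Let $\varrho$ be as in Subsection 2.4, extended by $0$ to $u\le0$, and consider

$$r^{1-d}(r^{d-1}u')'=-4\pi\varrho(u),\qquad u(0)=V^2/2,\qquad u'(0)=0. \tag{A.1}$$

The solution is decreasing and global. We take $\Phi_0=-u(r)$, where $r$ is the distance to a plane ($d=1$), a line ($d=2$) or a point ($d=3$). This defines a monotone steady state, which is smooth if $F$ is. The function $r^{d-1}u'$ is negative and nonincreasing, so $u\to-\infty$ when $d\le2$. The matter is then confined to a slab or a tube, which proves (i).

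For (ii), take $d=3$, $V^2=2$ and $F_n(e)=c\exp(1/(ne))$ for $e<0$, with $F_n(e)=0$ for $e\ge0$. We choose $c$ so that $4\pi\varrho_n(u)\to u_+^{3/2}$ locally uniformly. The solutions $u_n$ of (A.1) converge to $\theta$ in $C^1_{\rm loc}$. Since $\theta'(s_1)<0$, for large $n$ they vanish at radii $R_n\to s_1$. By (2.8),

$$\frac{\sup U_n}{V^2}=\frac12\big(1-R_nu_n'(R_n)\big)\longrightarrow J .$$

These states are spherical and compactly supported, with $F_n'<0$ on $(-\infty,0)$. By [18], such states are stable up to translations in the norm $\|(1+|v|^2)f\|_{L^1}$, under perturbations which are small in $L^1$ and in energy and bounded in $L^\infty$. Moreover $g\mapsto\mathcal B\phi_g$ is compact on $X$. Any spectrum of $L$ in $\{\operatorname{Re}\lambda>0\}$ would thus consist of eigenvalues, and these are excluded by [1, 5]. ∎

## References

[1] V. A. Antonov, Remarks on the problem of stability in stellar dynamics, Soviet Astron. **4** (1961), 859–867; Solution of the problem of stability of a stellar system with Emden's density law and a spherical distribution of velocities, Vestnik Leningrad. Univ. **19** (1962), 96–111.

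[2] J. Binney, S. Tremaine, *Galactic Dynamics*, 2nd ed., Princeton University Press, 2008.

[3] S. Chandrasekhar, *An Introduction to the Study of Stellar Structure*, University of Chicago Press, 1939.

[4] S. Chandrasekhar, E. Fermi, Problems of gravitational stability in the presence of a magnetic field, Astrophys. J. **118** (1953), 116–141.

[5] J. P. Doremus, M. R. Feix, G. Baumann, Stability of encounterless spherical stellar systems, Phys. Rev. Lett. **26** (1971), 725–728.

[6] S. Earnshaw, On the nature of the molecular forces which regulate the constitution of the luminiferous ether, Trans. Cambridge Philos. Soc. **7** (1842), 97–112.

[7] A. M. Fridman, V. L. Polyachenko, *Physics of Gravitating Systems I*, Springer, 1984.

[8] B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry of positive solutions of nonlinear elliptic equations in $\mathbb R^n$, Adv. Math. Suppl. Stud. **7A** (1981), 369–402.

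[9] J. Goodman, An instability test for nonrotating galaxies, Astrophys. J. **329** (1988), 612–617.

[10] Y. Guo, Z. Lin, Unstable and stable galaxy models, Comm. Math. Phys. **279** (2008), 789–813.

[11] Y. Guo, W. Strauss, Instability of periodic BGK equilibria, Comm. Pure Appl. Math. **48** (1995), 861–894.

[12] O. Heckmann, E. Schücking, Bemerkungen zur Newtonschen Kosmologie I, Z. Astrophys. **38** (1955), 95–109.

[13] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.

[14] J. H. Jeans, The stability of a spherical nebula, Philos. Trans. Roy. Soc. London A **199** (1902), 1–53.

[15] M. K.-H. Kiessling, The "Jeans swindle": a true story, mathematically speaking, Adv. Appl. Math. **31** (2003), 132–149.

[16] H. B. Lawson, J. Simons, On stable currents and their application to global problems in real and complex geometry, Ann. of Math. **98** (1973), 427–450.

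[17] P. Ledoux, Sur la stabilité gravitationnelle d'une nébuleuse isotherme, Ann. Astrophys. **14** (1951), 438–447.

[18] M. Lemou, F. Méhats, P. Raphaël, Orbital stability of spherical galactic models, Invent. Math. **187** (2012), 145–194.

[19] Z. Lin, Instability of periodic BGK waves, Math. Res. Lett. **8** (2001), 521–534.

[20] Z. Lin, Nonlinear instability of periodic BGK waves for Vlasov–Poisson system, Comm. Pure Appl. Math. **58** (2005), 505–528.

[21] C. Nipoti, On the Jeans criterion for hydrostatic and infalling gas, arXiv:2601.07929 (2026).

[22] G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov–Poisson system, in *Handbook of Differential Equations: Evolutionary Equations*, Vol. 3, Elsevier, 2007, 383–476.

[23] M. Roshan, A. Habibi, Jeans criterion in hydrostatic stratified media, arXiv:2607.23656 (2026).
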